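# Color-avoiding paths in tournaments and a proof of the Gowers–Long conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fox, Sudakov and Wigderson proved that every $q$-edge-colored tournament on $N$ vertices has a directed path on $c_qN^{1-O(1/\sqrt{\log q})}$ vertices that misses a color. We improve this to $c_q(N/\log N)^{1-1/(q-1)}$, and show that the exponent cannot exceed $1-1/(q-1/6)$. For transitive tournaments we prove the sharp bound $N^{1-1/q}$ for every $q$. The case $q=3$ solves a problem of Loh and proves the conjecture of Gowers and Long that a 2-increasing sequence in $[n]^3$ has at most $n^{3/2}$ terms.

## 1. Introduction

Paths and cycles in tournaments are directed, and their *length* is their number of vertices. Suppose the edges of a tournament are colored from $[q]=\{1,\dots,q\}$. A path is *$i$-avoiding* if it has no edge of color $i$, and *color-avoiding* if it is $i$-avoiding for some $i\in[q]$.

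Let $g_q(N)$ be the largest $n$ such that every $q$-edge-colored $N$-vertex tournament has a color-avoiding path of length $n$. Define $f_q(N)$ in the same way for transitive tournaments. These functions are called $g_{q,q-1}$ and $f_{q,q-1}$ in [2].

For vectors $x,y$, write $x<_r y$ if $x_i<y_i$ for at least $r$ coordinates $i$. A sequence of vectors is *$r$-increasing* if $x<_r y$ whenever $x$ precedes $y$. A set is *$r$-comparable* if any two distinct members satisfy $x<_r y$ or $y<_r x$.

### Previous results

Order $[m]^q$ lexicographically and color each pair by the first coordinate in which it differs. This standard construction gives $f_q(m^q)\le m^{q-1}$, and hence
$$g_q(N)\le f_q(N)\le(1+o(1))N^{1-1/q}.$$

For arbitrary tournaments, the best lower bounds we know of are the elementary $\sqrt N$ and the main theorem of Fox, Sudakov and Wigderson [2]:
$$g_q(N)\ge c_qN^{1-O(1/\sqrt{\log q})}.$$

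More was known for transitive tournaments.

- Loh [5] introduced the problem and proved $f_3(N)\ge \sqrt N\,2^{\Omega(\log^*N)}$.
- Gowers and Long [4] proved $f_3(N)\ge N^{1/2+\varepsilon}$ for a very small $\varepsilon>0$. They conjectured that a 2-increasing sequence in $[n]^3$ has at most $n^{3/2}$ terms, or equivalently that $f_3(N)\ge N^{2/3}$. See [1] for a recent account.
- Wagner [8] proved the conjectured bound for colorings with no rainbow triangle. Tidor, Wang and Yang [7] treated related special classes.
- As observed by Pohoata, an inequality of Sawin and Tao [6] gives $f_q(N)\ge N^{1-2/q}$; see [2, Section 1.2].

Let $G(n)$ be the largest size of a 2-comparable subset of $[n]^3$. Determining $G(n)$ is Stein's tripod packing problem. The function $G$ is nondecreasing, and it is supermultiplicative by the product construction in [4]. Therefore $G(n)=n^{\tau+o(1)}$ for some constant $\tau$. Trivially $\tau\le2$, and Gowers and Long [4] proved $\tau\ge1.546$. To our knowledge it is open whether $\tau<2$.

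### New results

**Theorem 1.** *For all $q\ge3$ and $N\ge2$,*
$$g_q(N)\ \ge\ \left(\frac{N}{16q^9\log_2N}\right)^{1-\frac1{q-1}}.$$

For $q\ge4$, this exponent exceeds even the exponents previously known for transitive tournaments. The proof uses the following sharp result.

**Theorem 2.** *Let $q\ge2$.*

*(a) A $(q-1)$-increasing sequence in $[n_1]\times\dots\times[n_q]$ has at most $(n_1\cdots n_q)^{1/(q-1)}$ terms.*

*(b) In a $q$-edge-colored transitive tournament on $N$ vertices, let $\ell_i$ be the maximum length of an $i$-avoiding path. Then $\ell_1\cdots\ell_q\ge N^{q-1}$.*

*In particular $f_q(N)\ge N^{1-1/q}$, with equality whenever $N$ is a perfect $q$th power.*

The case $q=3$ is the Gowers–Long conjecture. For $q\ge4$, the maximum size of a $(q-1)$-comparable subset of $[n]^q$ equals the maximum length of a $(q-1)$-increasing sequence in $[n]^q$ [2, Proposition 1.5]. So both are $(1+o(1))n^{q/(q-1)}$.

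Our last result shows that Theorem 1 is close to optimal.

**Theorem 3.** *Fix $q\ge4$ and put $\lambda=q-2+\frac1{\tau-1}$. Then $g_q(N)\le N^{1-1/\lambda+o(1)}$.*

Since $\tau\ge1.546$, we have $\lambda<q-\frac16$. Thus, for fixed $q\ge 4$ and large $N$,
$$N^{1-\frac1{q-1}-o(1)}\ \le\ g_q(N)\ \le\ N^{1-\frac1{q-1/6}}\ <\ N^{1-\frac1q}\ \le\ f_q(N).$$
The exponent for arbitrary tournaments is therefore $1-1/q-\Theta(1/q^2)$. Also, transitive tournaments are not extremal, which answers [2, Problem 5.1] for every $q\ge4$.

We do not determine the exact exponent of $g_q$, and Theorem 1 gives nothing new for $q=3$. However, $\tau=2$ would give $\lambda=q-1$. So improving the exponent in Theorem 1 for even one $q\ge4$ would yield a power saving for tripod packing.

### Methods and credit

We prove Theorem 2 through an inequality for boxes. Replacing integer vectors by boxes and optimizing their side lengths is an idea of Gowers and Long [4]. We show that an optimal family determines a second, dual family of boxes that covers the unit cube. This plan was suggested by the weighted approach to the joints problem, as in Yu and Zhao [9]. An analogy between Loh's problem and joints was noted in [7].

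Theorem 1 follows by a reduction to Theorem 2 that sacrifices one color. The reduction develops the observation of [2] that many cyclic triangles force a long path with three colors. It also uses the maximal acyclic subgraph argument from the standard proof of the Gallai–Hasse–Roy–Vitaver theorem (see [3] for the theorem). The proofs of Theorems 1 and 2 are self-contained.

## 2. The transitive case

Consider a sequence of boxes
$$B_a=I_a^1\times\dots\times I_a^q\subseteq[0,1]^q,\qquad I_a^i=[l_a^i,r_a^i],\qquad a\in[N].$$
Intervals of length zero are allowed. Write
$$a\lhd_i b\quad\text{if}\quad a<b\ \text{ and }\ r_a^i>l_b^i,$$
and call such a pair an *$i$-conflict*. The sequence is *admissible* if each pair is an $i$-conflict for at most one $i$.

We will repeatedly use the following splitting property:
$$\text{if } a<b<c\text{ and }a\lhd_i c,\text{ then }a\lhd_i b\text{ or }b\lhd_i c.\tag{S}$$
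Indeed, otherwise $r_a^i\le l_b^i\le r_b^i\le l_c^i$.

**Theorem 4.** *For $q\ge2$, every admissible sequence satisfies*
$$\sum_a\operatorname{vol}(B_a)^{1/(q-1)}\le1.$$

*Proof of Theorem 2 from Theorem 4.* For (a), replace each vector $x$ by the box $\prod_i[(x_i-1)/n_i,\ x_i/n_i]$. A pair is an $i$-conflict exactly when its $i$th coordinate fails to increase strictly. So the boxes form an admissible sequence, and each has volume $1/(n_1\cdots n_q)$.

For (b), let $x_i(v)$ be the maximum length of an $i$-avoiding path ending at $v$. If $u\to v$ has color $j$, then $x_i(u)<x_i(v)$ for every $i\ne j$. Now apply (a) with $n_i=\ell_i$. ∎

The rest of this section proves Theorem 4.

### 2.1. A maximizer

Admissibility says that for all $a<b$ and $i\ne j$, either $r_a^i\le l_b^i$ or $r_a^j\le l_b^j$. This is a closed condition. By compactness, the sum in Theorem 4 attains a maximum $\Lambda>0$ over admissible sequences of $N$ boxes.

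Take a maximizer and delete its boxes of volume zero. What remains is a maximizer among sequences of its own length, since any admissible sequence can be padded by appending copies of the point $(1,\dots,1)$. So we may assume that all $N$ boxes have positive volume. Define
$$\nu_a=\frac{\operatorname{vol}(B_a)^{1/(q-1)}}{\Lambda},\qquad \beta_a^i=\frac{\nu_a}{|I_a^i|}.$$
Then $\sum_a\nu_a=1$, and
$$\sum_a\prod_{i=1}^q\beta_a^i=\sum_a\frac{\nu_a^q}{(\Lambda\nu_a)^{q-1}}=\Lambda^{-(q-1)}.\tag{1}$$
We will cover $[0,1]^q$ by $N$ boxes, the $a$th of which has side lengths $\beta_a^1,\dots,\beta_a^q$. By (1), this gives $\Lambda\le1$.

### 2.2. A tiling of the square for each coordinate

**Lemma 5.** *For each $i\in[q]$ there are closed intervals $R_a^i\subseteq[0,1]$, $a\in[N]$, with $|R_a^i|=\beta_a^i$ and the following properties.*

- **(T1)** *The rectangles $I_a^i\times R_a^i$ cover $[0,1]^2$.*
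- **(T2)** *If $a\lhd_i b$, then $\max R_a^i\le\min R_b^i$.*
- **(T3)** *If $a<b$, $r_a^i=l_b^i$ and $\max R_a^i>\min R_b^i$, then $a\lhd_j b$ for some $j\ne i$.*

*Proof.* Fix $i$ and omit the superscript $i$. For $0\le t\le N$, define the step function
$$h_t=\sum_{u\le t}\beta_u\mathbf 1_{I_u}$$
on $(0,1)$. We disregard its values at the finitely many endpoints of the intervals $I_u$.

For a point $\xi\in(0,1)$, put
$$P(t)=\sum_{u\le t:\ r_u=\xi}\beta_u,\qquad Q(t)=\sum_{u\le t:\ l_u=\xi}\beta_u,\qquad M(t)=\sum_{u\le t:\ l_u<\xi<r_u}\beta_u.$$
The one-sided limits of $h_t$ at $\xi$ are
$$h_t(\xi-)=P(t)+M(t),\qquad h_t(\xi+)=Q(t)+M(t).\tag{2}$$

The *$(s,t)$-shift at $\xi$* moves the following endpoints to $\xi+\varepsilon$: every $r_u=\xi$ with $u\le s$, and every $l_v=\xi$ with $v\le t$. All other endpoints stay fixed, including those in other coordinates. For small $|\varepsilon|$, the sum being maximized changes by
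$$\frac{\Lambda}{q-1}\bigl(P(s)-Q(t)\bigr)\varepsilon+O(\varepsilon^2).\tag{3}$$

Any new conflict is an $i$-conflict between indices $u<v$ that originally had $r_u=l_v=\xi$. Moreover,
$$u\le s\text{ and }v>t\ \text{ if }\varepsilon>0,\qquad\qquad u>s\text{ and }v\le t\ \text{ if }\varepsilon<0.\tag{4}$$
The shift preserves admissibility unless one of these pairs is a $j$-conflict for some $j\ne i$. We apply maximality to four shifts.

*Step 1: each $h_t$ is nonincreasing.* By (4), the $(t,t)$-shift with $\varepsilon<0$ creates no conflict. So (3) gives $P(t)\ge Q(t)$. By (2), $h_t(\xi-)\ge h_t(\xi+)$ at every $\xi$.

*Step 2: $h_N=1$.* The $(N,N)$-shift creates no conflict for either sign of $\varepsilon$. Hence $P(N)=Q(N)$ at every $\xi$, so $h_N$ is constant. Its integral is $\sum_a\nu_a=1$.

*Step 3: $h_{a-1}$ is constant on $I_a$.* Let $l_a<\xi<r_a$, and consider the $(a-1,a-1)$-shift with $\varepsilon>0$. A new conflict $u<v$ has $u<a\le v$. Also $v\ne a$, since $l_v=\xi$.

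In the original sequence, $r_u=\xi>l_a$ and $r_a>\xi=l_v$, so $u\lhd_i a$ and $a\lhd_i v$. By (S) and admissibility, $u\lhd_j v$ is impossible for $j\ne i$. The shift therefore preserves admissibility, and so $P(a-1)\le Q(a-1)$. Together with Step 1, this shows that $h_{a-1}$ has no jump at $\xi$.

Let $c_a$ be the value of $h_{a-1}$ on $I_a$, and define
$$R_a=[c_a,\ c_a+\beta_a].$$
If $\xi$ is not an endpoint, then $R_a=[h_{a-1}(\xi),h_a(\xi)]$ for every $a$ with $\xi\in I_a$. These intervals lie end to end from $0$ to $h_N(\xi)=1$. Hence all $R_a$ lie in $[0,1]$, and (T1) follows because the rectangles are closed.

If $a\lhd_i b$, choose non-endpoints $\xi\in I_a$ and $\xi'\in I_b$ with $\xi'<\xi$. Then
$$\max R_a=h_a(\xi)\le h_a(\xi')\le h_{b-1}(\xi')=\min R_b,$$
which proves (T2).

*Step 4: proof of (T3).* Put $\xi=r_a=l_b$, and consider the $(a,b-1)$-shift with $\varepsilon>0$. By (2),
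$$P(a)-Q(b-1)=\max R_a-\min R_b+M(b-1)-M(a)>0.$$
The shift increases the sum, so it must violate admissibility. By (4), there are $u\le a$, $v\ge b$ and $j\ne i$ with $r_u=l_v=\xi$ and $u\lhd_j v$.

If $u<a$, then $u\lhd_i a$, because $r_u=r_a>l_a$. So (S) gives $a\lhd_j v$, which also holds if $u=a$. If $v>b$, then $b\lhd_i v$, because $r_b>l_b=l_v$. So (S) gives $a\lhd_j b$, which also holds if $v=b$. ∎

### 2.3. The dual boxes cover the cube

**Lemma 6.** *The boxes $R_a^1\times\dots\times R_a^q$, $a\in[N]$, cover $[0,1]^q$.*

*Proof.* The boxes are closed. It therefore suffices to cover each $\eta\in(0,1)^q$ such that no $\eta_i$ is an endpoint of any $R_a^i$. Put
$$C_i=\{a\in[N]:\eta_i\in R_a^i\}.$$
We must show that $C_1\cap\dots\cap C_q\ne\varnothing$.

Call an index $v\notin C_i$ *$i$-low* if $\max R_v^i<\eta_i$, and *$i$-high* if $\min R_v^i>\eta_i$.

By (T2), $C_i$ contains no $i$-conflict. By (T1), the intervals $I_a^i$ with $a\in C_i$ cover $[0,1]$. Hence $C_i$ is nonempty, and these intervals lie end to end in increasing order of $a$.

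An *$i$-gap* is a pair $(a,b)$ of consecutive elements $a<b$ of $C_i\cup\{0,N+1\}$. A *gap* is an $i$-gap for some $i$. We first prove three facts.

**(G1)** *If $u\lhd_i v$ and $v$ is not $i$-high, then $u$ is $i$-low.*

This is immediate from (T2).

**(G2)** *Let $(a,b)$ be an $i$-gap and let $a<v<b$. If $v$ is $i$-low, then $b\le N$ and $v\lhd_i b$. If $v$ is $i$-high, then $a\ge1$ and $a\lhd_i v$.*

Choose $d\in C_i$ such that the interiors of $I_d^i$ and $I_v^i$ meet. If $v<d$, then $v\lhd_i d$, so $v$ is $i$-low by (G1). In this case $b\le d$ and $l_b^i\le l_d^i<r_v^i$. If $d<v$, then $d\lhd_i v$, so $v$ is $i$-high by (G1). In this case $a\ge d$ and $r_a^i\ge r_d^i>l_v^i$. This proves (G2).

**(G3)** *Let $(a,b)$ be an $i$-gap with $1\le a<b\le N$. Then $a\lhd_j b$ for some $j\ne i$. If, for this $j$, the index $a$ is $j$-low and $b$ is $j$-high, then some $j$-gap $(a',b')$ satisfies $a'<a<b<b'$.*

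We have $r_a^i=l_b^i$ and $\max R_a^i>\eta_i>\min R_b^i$, so the first assertion follows from (T3).

Suppose the second assertion fails. Since $a,b\notin C_j$, some element of $C_j$ lies strictly between $a$ and $b$. By (G2), the first such element forms a $j$-conflict with $a$. Let $d$ be the last element of $C_j$ between $a$ and $b$ with $a\lhd_j d$, and let $(d,d')$ be the $j$-gap starting at $d$.

We claim that $d\lhd_j b$. If $d'>b$, this follows from (G2), since $b$ is $j$-high. If $d'<b$, then the choice of $d$ gives
$$r_d^j=l_{d'}^j\ge r_a^j>l_b^j.$$
Thus both $a\lhd_j d$ and $d\lhd_j b$ hold. But (G2), applied to the $i$-gap $(a,b)$, gives $a\lhd_i d$ or $d\lhd_i b$. This contradicts admissibility and proves (G3).

We now find a common element of the sets $C_i$. Call a gap $(a,b)$ *maximal* if no gap $(a',b')$ has $a'\le a$ and $b'>b$. Call it *good* if it is maximal, $b\le N$, and
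$$\text{for each $v$ with $a<v<b$, there is $j$ such that $v$ is $j$-low and }v\lhd_j b.\tag{5}$$
Among the gaps of the form $(0,b)$, one with largest $b$ is good, by (G2). So good gaps exist. Choose a good gap $(a_0,c)$ with $c$ as large as possible. We claim that $c$ lies in every $C_i$.

Suppose not. Then some gap $(a,b)$ has $a<c<b$. Choose one with $b$ as large as possible, and say it is an $i$-gap. This gap is maximal. We will show that it is good, contradicting the choice of $c$.

Since $(a_0,c)$ is maximal, we have $a_0<a<c$. By (5), there is $j$ such that $a$ is $j$-low and $a\lhd_j c$. Since $a\in C_i$, we have $j\ne i$. So $a\lhd_i c$ fails, and (G2) gives
$$b\le N\qquad\text{and}\qquad c\lhd_i b.$$

By (G3), $a\lhd_k b$ for some $k\ne i$. Since $c\lhd_i b$, property (S) forces $a\lhd_k c$, and so $k=j$. Thus $a\lhd_j b$. As $a$ is $j$-low and $(a,b)$ is maximal, (G3) shows that $b$ is not $j$-high.

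Now let $a<v<b$.

- If $v$ is $i$-low, then $v\lhd_i b$ by (G2).
- If $v$ is $i$-high, then $a\lhd_i v$ by (G2). Applying (S) to $a\lhd_j b$ gives $v\lhd_j b$. Then $v$ is $j$-low by (G1).

So $(a,b)$ satisfies (5) and is good. This is the required contradiction. ∎

Lemma 6 and (1) give $\Lambda^{-(q-1)}\ge1$, so $\Lambda\le 1$. This proves Theorem 4, and with it Theorem 2.

## 3. Arbitrary tournaments

Throughout this section, $q\ge3$ and $T$ is a $q$-edge-colored tournament. A *three-colored cycle* is a directed cycle whose edges use at most three colors. We count a single vertex as a three-colored cycle of length one.

A *chain* is a sequence $Z_1,\dots,Z_t$ of vertex-disjoint three-colored cycles such that, whenever $p<p'$, every edge between $Z_p$ and $Z_{p'}$ is directed towards $Z_{p'}$. Different cycles may use different colors. Let $\sigma(T)$ be the maximum total number of vertices in a chain.

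We first find a large chain, and then convert it into an increasing sequence in dimension $q-1$.

### 3.1. Finding a large chain

Write $d^+$ for out-degree in $T$.

**Lemma 7.** *Let $L\ge1$ be the maximum length of a three-colored cycle in $T$. Suppose $V(T)=X\sqcup Y$, with $d^+(x)\ge d^+(y)$ for all $x\in X$ and $y\in Y$. Then every matching of edges directed from $Y$ to $X$ has fewer than $12q^7L$ edges.*

*Proof.* We use a standard fact: an undirected graph with $n$ vertices and more than $Ln$ edges has a subgraph of minimum degree at least $L+1$, and hence a cycle of length greater than $L$.

Set
$$\kappa=\binom q3,\qquad h=17\kappa L,\qquad k=3\kappa h,\qquad p=8k=408\kappa^2L.$$
Since $q/3\le\kappa\le q^3/6$, we have $p\ge8q^2L$ and $qp<12q^7L$. If the lemma fails, there are therefore $p$ disjoint edges $y_s\to x_s$, $s\in[p]$, all of one color, with $x_s\in X$ and $y_s\in Y$. Let $H$ be the set of all edges directed from $\{y_1,\dots,y_p\}$ to $\{x_1,\dots,x_p\}$.

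*Step 1: $H$ is dense.* Form a graph on $[p]$ by joining $s$ and $t$ when both $x_s\to y_t$ and $x_t\to y_s$. Label the edge $st$ by the set of colors of these two tournament edges. There are at most $q^2$ labels.

A cycle $s_1\dots s_r$ whose edges all have the same label gives a three-colored cycle
$$y_{s_1}\to x_{s_1}\to y_{s_2}\to x_{s_2}\to\dots\to x_{s_r}\to y_{s_1}.$$
Hence each label occurs at most $Lp$ times, and the graph has at most $q^2Lp\le p^2/8$ edges. Each nonadjacent pair contributes an edge to $H$, as does each matching edge. So
$$|H|\ge p+\binom p2-\frac{p^2}8\ge\frac{3p^2}8.$$

*Step 2: many edges of $H$ lie in many cyclic triangles.* Call an edge of $H$ *poor* if it lies in fewer than $k$ cyclic triangles of $T$, and *rich* otherwise. For an edge $y\to x$ of $H$,
$$0\le d^+(x)-d^+(y)=|\{w:x\to w\to y\}|-|\{w:y\to w\to x\}|-1.$$
So if this edge is poor, then fewer than $k$ vertices $w$ satisfy $y\to w\to x$.

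Fix $x$, and consider the vertices $y$ for which $y\to x$ is a poor edge of $H$. They induce a tournament with all out-degrees less than $k$, so there are at most $2k$ of them. Thus at most $2kp=p^2/4$ edges are poor, and at least $p^2/8$ are rich.

*Step 3: a long three-colored cycle.* Assign to each rich edge a set of three colors such that at least $k/\kappa=3h$ cyclic triangles through that edge use only colors from this set. Some set $S$ is assigned to at least $p^2/(8\kappa)$ edges. By averaging, we can choose $h$ of the $x_s$ and $h$ of the $y_s$ that span at least
$$\frac{h^2}{8\kappa}>2hL$$
of these edges. Ignoring directions, these edges contain a cycle of length greater than $L$.

Traverse this cycle. Its steps from $Y$ to $X$ agree with the orientation of $T$. It has at most $h$ steps from some $x\in X$ to some $y\in Y$. Replace each of these by a path $x\to w\to y$ with colors in $S$. There are at least $3h$ choices for each $w$, so we can take the new vertices distinct and outside the $2h$ chosen vertices. The result is a directed cycle of length greater than $L$ with all colors in $S$, a contradiction. ∎

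**Lemma 8.** *If $T$ has $N\ge2$ vertices, then $\sigma(T)\ge N/(48q^7\log_2N)$.*

*Proof.* We show by induction on $d\ge0$ that
$$|V(T)|\le2^d\quad\text{implies}\quad |V(T)|\le(1+24q^7d)\,\sigma(T).\tag{6}$$
This is clear if $T$ has at most one vertex.

Otherwise, sort the vertices by out-degree and split them into sets $X,Y$ as in Lemma 7, each of size at most $2^{d-1}$. Delete the vertices of a maximal matching directed from $Y$ to $X$. By Lemma 7, fewer than $24q^7L$ vertices are deleted. Also $L\le\sigma(T)$, since a single cycle is a chain.

Let $X_0\subseteq X$ and $Y_0\subseteq Y$ be the remaining sets. All edges between them are directed from $X_0$ to $Y_0$, so $\sigma(T[X_0])+\sigma(T[Y_0])\le\sigma(T)$. By induction,
$$|V(T)|\le24q^7\sigma(T)+\bigl(1+24q^7(d-1)\bigr)\sigma(T).$$
This proves (6). Finally, $1+24q^7\lceil\log_2N\rceil\le48q^7\log_2N$ for every integer $N\ge2$. ∎

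### 3.2. From a chain to an increasing sequence

**Lemma 9.** *Suppose every color-avoiding path in $T$ has length at most $n$. Then $[n]^{q-1}$ contains a $(q-2)$-increasing sequence with at least $3\sigma(T)/q^2$ terms.*

*Proof.* Take a chain with $\sigma(T)$ vertices. For each of its cycles, fix a *palette*: a set of exactly three colors containing the colors of the cycle's edges. By averaging, some color lies in the palettes of cycles with at least $3\sigma(T)/q$ vertices in total. Rename this color $q$, and keep only these cycles. Call them $Z_1,\dots,Z_t$, in chain order. We identify each cycle with its vertex set when convenient.

For $i\in[q-1]$ and $v\in Z_p$, consider the $i$-avoiding paths in $T[Z_1\cup\dots\cup Z_p]$ that end at $v$. Let $\mathrm{out}_i(v)$ be their maximum length. Let $\mathrm{in}_i(v)$ be the maximum length of those that meet $Z_p$ only in $v$. Then $1\le\mathrm{in}_i(v)\le\mathrm{out}_i(v)\le n$. Concatenating paths gives two facts.

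- **(A)** If $u\in Z_p$ and $v\in Z_{p'}$ with $p<p'$, and the edge $uv$ does not have color $i$, then $\mathrm{out}_i(u)<\mathrm{in}_i(v)$.
- **(B)** If $T[Z_p]$ has an $i$-avoiding path from $u$ to $v$ with $e$ edges, then $\mathrm{out}_i(v)\ge\mathrm{in}_i(u)+e$.

**Claim.** *Let $Z$ be one of the cycles, and put $s=\lceil|Z|/q\rceil$. There are $v_1,\dots,v_s\in Z$ and a $(q-2)$-increasing sequence $x(v_1),\dots,x(v_s)$ in $\mathbb Z^{q-1}$ such that*
$$\mathrm{in}_i(v_k)\le x_i(v_k)\le\mathrm{out}_i(v_k)\qquad\text{for all }i\in[q-1],\ k\in[s].\tag{7}$$

To deduce the lemma, concatenate these sequences in chain order. Consider two selected vertices in different cycles. By (A) and (7), every coordinate increases strictly from the earlier to the later one, except possibly the coordinate indexed by the color of their edge. So the whole sequence is $(q-2)$-increasing. It lies in $[n]^{q-1}$ and has at least $\sum_p|Z_p|/q\ge3\sigma(T)/q^2$ terms.

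It remains to prove the claim. Let the palette of $Z$ be $\{j,j',q\}$.

*Coordinates in the palette.* Let $i\in\{j,j'\}$. Choose a maximal acyclic set $A$ among the edges of $T[Z]$ whose color is not $i$. For $v\in Z$, let $x_i(v)$ be the maximum of $\mathrm{in}_i(u)+e$ over all paths in $A$ ending at $v$, where $u$ is the first vertex and $e\ge0$ is the number of edges. The trivial path and (B) give $\mathrm{in}_i(v)\le x_i(v)\le\mathrm{out}_i(v)$.

Since $A$ is acyclic, $x_i$ increases strictly along its edges. By maximality of $A$, the ends of any edge of $T[Z]$ not colored $i$ are joined by a directed path in $A$, in one direction or the other. So these ends have different values of $x_i$.

Every edge of $T[Z]$ avoids $j$ or $j'$. Hence the pairs $(x_j(v),x_{j'}(v))$, $v\in Z$, are all distinct.

*Coordinates outside the palette.* For each of the other $q-3$ colors $i$, choose $u_i\in Z$ with $\mu_i=\mathrm{in}_i(u_i)$ as large as possible. Mark the $s-1$ consecutive vertices of the cycle that start at $u_i$. The cycle avoids color $i$, and any unmarked vertex $v$ is at least $s-1$ steps along it from $u_i$. So (B) gives
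$$\mathrm{in}_i(v)\le\mu_i\qquad\text{and}\qquad\mathrm{out}_i(v)\ge\mu_i+s-1.\tag{8}$$

Since $|Z|\ge q(s-1)+1$, at least $s$ vertices remain unmarked after all $q-3$ colors have been treated. Choose $s$ of them, and list them as $v_1,\dots,v_s$ in increasing lexicographic order of $(x_j,x_{j'})$. For each $i$ outside the palette, put
$$x_i(v_k)=\mu_i+k-1.$$
Then (7) follows from (8).

If $k<k'$, every coordinate outside the palette increases strictly from $v_k$ to $v_{k'}$. So does at least one of the coordinates $j,j'$. This proves the claim. ∎

*Proof of Theorem 1.* Let $T$ have $N$ vertices, and let $n$ be the maximum length of a color-avoiding path in $T$. Lemmas 8 and 9, together with Theorem 2(a) in dimension $q-1\ge2$, give
$$\frac{N}{16q^9\log_2N}\le\frac{3\sigma(T)}{q^2}\le n^{\frac{q-1}{q-2}}.$$
Rearranging proves the theorem. ∎

## 4. The upper bound

*Proof of Theorem 3.* Take a 2-comparable set of $M=G(n)$ triples in $[n]^3$. As in [2], make it a tournament $T_0$ by directing $x\to y$ when $x<_2y$. Give this edge a color $j\in[3]$ such that both coordinates other than $j$ increase strictly. For $i\in[3]$, coordinate $i$ increases strictly along any $i$-avoiding path. So such a path has length at most $n$.

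Put $m=\lceil M/n\rceil$, and take one copy of $T_0$ for each word in $[m]^{q-3}$. Direct all edges between different copies according to the lexicographic order of their words. Give such an edge color $3+k$, where $k$ is the first position in which the two words differ. The resulting tournament has $N_n=Mm^{q-3}$ vertices. A path never returns to a copy that it has left.

For $i\le3$, an $i$-avoiding path uses at most $n$ vertices of each copy. Its length is therefore at most $nm^{q-3}$.

Now consider a path avoiding color $3+k$. Each time it moves to a new copy, the word with its $k$th letter deleted increases strictly in lexicographic order. So the path visits at most $m^{q-4}$ copies, and its length is at most $Mm^{q-4}\le nm^{q-3}$.

Hence $g_q(N_n)\le nm^{q-3}$. As $n\to\infty$, we have $M=n^{\tau+o(1)}$ and $m=n^{\tau-1+o(1)}$. Therefore
$$N_n=m^{\lambda+o(1)}\qquad\text{and}\qquad nm^{q-3}=m^{\lambda-1+o(1)}.$$
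This proves the bound for $N=N_n$.

For general $N$, take the least $n$ with $N_n\ge N$ and pass to a subtournament. Since $\log N_n/\log N_{n-1}\to1$, we have $N_n=N^{1+o(1)}$, and the theorem follows. ∎
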